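\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Step}[1]{\par\smallskip\noindent{\it Step} #1.}
\newcommand{\te}{\tilde e}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rot}{rot}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\begin{center}
{\LARGE Global Existence of Large Smooth Solutions to the\\[2pt]
Maxwell--Schr\"odinger Equations\\[4pt] in the Energy-Critical Dimension}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\bigskip

\noindent{\bf Abstract.}
We study the Maxwell--Schr\"odinger equations in four space dimensions, where the conserved energy is critical. We prove that every sufficiently regular initial datum, of any size and without symmetry, generates a unique global solution. The proof shows that a magnetic field of finite energy cannot trap a high frequency Schr\"odinger wave, however strongly the field concentrates.

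\section{Introduction}

A charged quantum particle and the classical electromagnetic field produced by it obey the Maxwell--Schr\"odinger system
\[
i\partial_tu=(-\Delta_A+\phi)u,\quad
-\Delta\phi-\partial_t\Div A=|u|^2,\quad
\square A+\nabla(\partial_t\phi+\Div A)=J .
\]
Here $(u,\phi,A):\R^{1+d}\to\mathbb C\times\R\times\R^d$, and we write $D=\nabla-iA$, $\Delta_A=D\cdot D$ and $J=2\Im\bar uDu$. We fix the gauge by the Coulomb condition $\Div A=0$. With $P$ the projection onto divergence free fields, the system becomes
\begin{equation}\label{MS}
i\partial_tu=(-\Delta_A+\phi)u,\qquad \square A=PJ,\qquad \phi=(-\Delta)^{-1}|u|^2 .
\end{equation}
Its conserved charge and energy are
\[
\mathcal Q=\|u\|_2^2,\qquad
\mathcal E=\|Du\|_2^2+\tfrac12\bigl(\|\nabla\phi\|_2^2+\|\partial_tA\|_2^2+\|\nabla A\|_2^2\bigr).
\]
We prescribe $(u,A,\partial_tA)$ at $t=0$ in
\[
X^m=\{(u_0,A_0,A_1)\in H^m\oplus H^m\oplus H^{m-1};\ \Div A_0=\Div A_1=0\}.
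\]

Nakamitsu and Tsutsumi \cite{NT} constructed local regular solutions in every dimension and global ones for $d=1,2$. For $d=3$, global weak solutions are due to Guo, Nakamitsu and Strauss \cite{GNS}. Nakamura and Wada \cite{NW05,NW07} lowered the regularity in the local theory and obtained global strong solutions for large data. Bejenaru and Tataru \cite{BT} then proved global well-posedness in the energy space.

All these global results use that the energy is subcritical for $d\le3$. Under the dilation $(u,A)\mapsto(\lambda u(\lambda x),\lambda A(\lambda x))$, the quantities $\|Du\|_2^2$ and $\|\nabla A\|_2^2$ are multiplied by $\lambda^{4-d}$. For $d=4$, therefore, a field of bounded energy can act non-perturbatively at arbitrarily small scales. The corresponding problem for the Maxwell--Klein--Gordon system was solved by Krieger, Sterbenz and Tataru \cite{KST} for small energy, and by Oh and Tataru \cite{OT} and Krieger and L\"uhrmann \cite{KL} in general. For \eqref{MS} with $d=4$ we know of no global result on regular solutions, even for small energy. The purpose of this paper is to settle the question for all data.

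\begin{theorem}\label{thm1}
Let $d=4$ and let $m\ge4$ be an integer. For any initial datum in $X^m$, the system \eqref{MS} has a unique solution with $(u,A,\partial_tA)\in C(\R;X^m)$.
\end{theorem}

Slightly above the energy level, the growth of the solution is controlled by the conserved quantities alone.

\begin{theorem}\label{thm2}
Let $0<s<1/10$. For the solution in Theorem \ref{thm1}, put
\[
\mathcal N_s(t)=\|(1-\Delta_{A(t)})^{(1+s)/2}u(t)\|_2+\|(\nabla A,\partial_tA)(t)\|_{H^s}.
\]
Then $\mathcal N_s(t)\le Ce^{C|t|}\mathcal N_s(0)$, where $C$ depends only on $s$ and an upper bound for $\mathcal Q+\mathcal E$.
\end{theorem}

\begin{remark}
(1) Data in $\bigcap_mX^m$ give global smooth solutions.

(2) We do not treat uniqueness for data of merely finite energy, scattering, or the supercritical dimensions $d\ge5$.
\end{remark}

Let us describe the proof. A Schr\"odinger wave of frequency $\nu$ moves with speed about $\nu$, so it leaves a concentration of the field long before the field changes, unless it is trapped there. Following the idea of Koch and Tzvetkov \cite{KTz}, which was used for \eqref{MS} in \cite{NW07}, we divide time into intervals of length $1/\nu$. The Strichartz estimates for the wave equation show that the field is dispersed on all but boundedly many of them. On those where it is dispersed, a Morawetz estimate and the Stein--Tomas theorem give a gain. On the others we use the fact that $-\Delta_A$ has no eigenvalues when $\nabla A\in L^2(\R^4)$. These two facts make the coupling small on a time interval depending only on $\mathcal Q+\mathcal E$, and we close the estimates with the frequency envelopes of Tao \cite{Tao}.

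The published results on the absence of eigenvalues that we know, such as \cite{KoT,AHK}, do not cover general $\nabla A\in L^2(\R^4)$, so we include a proof of what we need. It combines $L^2$ Carleman estimates, as in \cite{KoT}, with Wolff's choice of weights \cite{Wo} and a quadratic inequality for the stress tensor. That inequality is a stationary relative of the interaction Morawetz estimate \cite{CKSTT,CCL} and of Serre's inequalities for positive tensors \cite{Se}.

The paper is arranged as follows. In \S2 we collect the basic estimates and the local theory. In \S3 we exclude eigenvalues. In \S4 we prove the dispersive estimate for the Schr\"odinger part (Proposition \ref{prop:disp}). In \S5 we derive an a priori bound at the energy level, and in \S6 we prove the theorems.

We finish with the notation. From now on $d=4$. We put $H=-\Delta_A$ and $B_{jk}=\partial_jA_k-\partial_kA_j$, so that $[D_j,D_k]=-iB_{jk}$. Repeated tensor indices are summed. The potential $A$ is always real and divergence free, with $A\in L^4$ and $\nabla A\in L^2$. Constants in $\lesssim$ may depend on an upper bound for $\|\nabla A\|_2$. Unless stated otherwise, $Q$ runs over the unit lattice cubes, and $3Q$ is the concentric cube of side $3$. Frequencies $\mu,\nu$ run over $1,2,4,\dots$. We denote by $P_\mu$ the inhomogeneous Littlewood--Paley projections and put $A_\mu=P_\mu A$. The partition of $[0,1]$ into intervals of length $1/\mu$ is denoted by $\mathcal I_\mu$, and $W^I(x)=\sup_{t\in I}|W(t,x)|$.

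\section{Preliminaries}

The diamagnetic inequality $|\partial_j|v||\le|D_jv|$ gives $\|v\|_4+\|\nabla v\|_2\lesssim\|Dv\|_2$. Thus $H$ is a nonnegative self-adjoint operator with form domain $H^1$. We put
\[
[v]_Q=\|v\|_{L^\infty(Q)}+\|Dv\|_{L^4(Q)}+\|DDv\|_{L^2(Q)} .
\]

\begin{lemma}\label{lem:ell}
If $v$ is in the domain of $H^2$, then $v$ is locally in the Sobolev space of order two, and
\begin{equation}\label{ell}
[v]_Q\lesssim\textstyle\sum_{j=0}^2\|H^jv\|_{L^2(3Q)} .
\end{equation}
If $v$ belongs to the spectral subspace of $H$ for $[0,4\nu^2]$, then
\begin{equation}\label{bern}
\|v\|_\infty+\|Dv\|_4+\nu\|v\|_4\lesssim\nu^2\|v\|_2 .
\end{equation}
\end{lemma}

\begin{proof}
Let $\zeta$ be a cutoff. Testing $Hw$ against $\zeta^2w$ bounds $\|\zeta Dw\|_2+\|\zeta w\|_4$ by local $L^2$ norms of $w$ and $Hw$. We apply this to $w=v$ and $w=Hv$. Then Kato's inequality $-\Delta|v|\le|Hv|$ gives the $L^\infty$ bound.

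Next, $\Delta v-2iA\cdot\nabla v=|A|^2v-Hv$ is locally in $L^2$. On a small ball, $A\cdot\nabla$ is a small perturbation of $\Delta$ both on $W^{2,4/3}$ and on $W^{2,2}$. Hence $v\in W^{2,2}_{\rm loc}$ and $Dv\in W^{1,2}_{\rm loc}$. For $w=\zeta v$, integration by parts, justified by mollifying $A$ and $w$, yields
\begin{gather*}
\|DDw\|_2^2\le\|Hw\|_2^2+C\|B\|_2\bigl(\|Dw\|_4^2+\|w\|_\infty\|DDw\|_2\bigr),\\
\|Dw\|_4^2\lesssim\|w\|_\infty\|DDw\|_2 .
\end{gather*}
This proves \eqref{ell}. Summing over $Q$ and rescaling gives \eqref{bern}.
\end{proof}

For $w\in W^{2,2}\cap L^\infty$ and a real constant $\lambda$, put $g=(H-\lambda^2)w$ and
\begin{gather*}
\rho=|w|^2,\quad q=\Re g\bar w,\quad p=\tfrac14\Delta\rho+\tfrac12q,\quad G_{jk}=\Re D_jw\overline{D_kw},\\
\mathcal F_k=-\Re g\overline{D_kw}-B_{jk}\Im\bar wD_jw .
\end{gather*}
The matrix $G$ is nonnegative, and the Leibniz rule gives
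\begin{equation}\label{stress}
\tr G=\lambda^2\rho+2p,\qquad \partial_jG_{jk}=\partial_kp+\mathcal F_k .
\end{equation}
Hence, for a vector field $X$,
\begin{equation}\label{vir}
\int G_{jk}\partial_jX_k=\int p\Div X-\int\mathcal F\cdot X .
\end{equation}
For $r\ge1$ we shall use the weight $a_r=(r^2+|x-x_0|^2)^{1/2}$. It satisfies $|\nabla a_r|\le1$, $0\le\nabla^2a_r\le1$ and $\Delta^2a_r\le0$. For $|x-x_0|\lesssim r$ we have $\nabla^2a_r\gtrsim r^{-1}$ and $-\Delta^2a_r\gtrsim r^{-3}$.

The next lemma is \cite[Lemma 1]{Wo}; see also \cite[Lemma 2.1]{CET}.

\begin{lemma}[Wolff]\label{lem:wolff}
Let $\mathfrak m\ne0$ be a finite positive measure with $r^{-1}\log\mathfrak m\{|x|\ge r\}\to-\infty$ as $r\to\infty$. Let $\bar{\mathfrak m}_k$ be $e^{2k\cdot x}\mathfrak m$ normalized to total mass one, and let $\mathcal B$ be a closed ball. Then there are $k_j\in\mathcal B$ and pairwise disjoint convex sets $\Omega_j$ such that
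\[
\bar{\mathfrak m}_{k_j}\bigl(\R^4\setminus(1+t)\Omega_j\bigr)\le\tfrac12e^{-t/C}\quad(t\ge0),\qquad
\textstyle\sum_j|\Omega_j|^{-1}\ge|\mathcal B|/C .
\]
Here the dilation is about the barycenter, and $C$ is an absolute constant.
\end{lemma}

We turn to the free equations.

\begin{lemma}\label{lem:ST}
Let $\Pi$ be a Fourier multiplier with symbol in $C_0^\infty(\R^4\setminus0)$, and let $r\ge1$. If $(i\partial_t+\Delta)w=g_1+g_2+g_3+g_4$ on $[t_0,t_1]$, then, with all norms taken over this interval,
\begin{align*}
\|\Pi w\|_{L^{10/3}_xL^2_t}\lesssim{}&\|w(t_0)\|_2+r^{-1/2}\|w\|_{L^2_{t,x}}+\|g_1\|_{L^1_tL^2_x}+r^{1/2}\|g_2\|_{L^2_{t,x}}\\
&+r^{3/16}\|g_3\|_{L^{8/5}_xL^2_t}+\Bigl(\sum_Q\|g_4\|_{L^2_tL^1(Q)}^{10/7}\Bigr)^{7/10}.
\end{align*}
The constant depends only on $\Pi$.
\end{lemma}

\begin{proof}
We add $iw/r$ to both sides and apply Duhamel's formula for the damped equation. The Stein--Tomas theorem on each sphere and Plancherel's theorem in $t$ give $\|e^{it\Delta}\Pi f\|_{L^{10/3}_xL^2_t}\lesssim\|f\|_2$. This handles $w(t_0)$ and $g_1$.

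By \cite{KRS}, $\|(-\Delta-z)^{-1}\|_{L^{10/7}\to L^{10/3}}\lesssim|z|^{-1/5}$. Hence $\Pi(-\Delta-\tau\pm i/r)^{-1}$ maps $L^{10/7}$ to $L^{10/3}$ uniformly in $\tau\in\R$. By the $TT^*$ argument its norm from $L^2$ to $L^{10/3}$ is $O(r^{1/2})$. By interpolation its norm from $L^{8/5}$ to $L^{10/3}$ is $O(r^{3/16})$. The remaining terms are now estimated by the Fourier transform in $t$ and Minkowski's inequality. For $g_4$ we first insert a second multiplier of the same type. Its Schwartz kernel converts the last norm into the norm of $L^{10/7}_xL^2_t$.
\end{proof}

For functions on $[0,1]\times\R^4$ we define
\[
\|W\|_{Z_\mu}=\|W\|_{L^\infty L^2}+\mu^{-2/5}\Bigl(\sum_{I\in\mathcal I_\mu}\|W^I\|_{5/2}^{20/3}\Bigr)^{3/20}.
\]
For a continuous $y:[0,1]\to L^2$ we define
\[
\|y\|_V=\|y(0)\|_2+\sup_{t_0<t_1<\cdots}\Bigl(\sum_j\|y(t_{j+1})-y(t_j)\|_2^{5/3}\Bigr)^{3/5}.
\]

\begin{lemma}\label{lem:wave}
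Suppose that all functions below have their Fourier support in that of $P_\mu$.

{\rm(i)} If $W=\sum_j1_{I_j}(t)e^{it|\nabla|}w_j$ with disjoint intervals $I_j$, then
\[
\|W\|_{Z_\mu}\lesssim\Bigl(\sum_j\|w_j\|_2^{5/2}\Bigr)^{2/5}.
\]

{\rm(ii)} If $W=e^{it|\nabla|}y(t)$, then
\[
\|W\|_{Z_\mu}+\mu^{-5/6}\|W\|_{L^2L^6}+\mu^{-1}\|W\|_{L^2L^8}+\||\nabla|^{-1}W\|_{L^2L^8}\lesssim\|y\|_V .
\]
\end{lemma}

\begin{proof}
We recall the Strichartz estimate \cite{KeT}
\[
\|e^{it|\nabla|}w\|_{L^qL^r}\lesssim\||\nabla|^{2-4/r-1/q}w\|_2\qquad(q\ge2,\ r<\infty,\ 2/q+3/r\le3/2).
\]
For a single free wave, (i) follows from the case $(q,r)=(20/3,5/2)$ and the inequality
\begin{equation}\label{sup}
W^I\le|I|^{-1}\int_I|W|\,dt+\int_I|\partial_tW|\,dt .
\end{equation}
In general $(W^I)^{5/2}\le\sum_j\bigl((e^{it|\nabla|}w_j)^I\bigr)^{5/2}$, and we apply Minkowski's inequality.

By the embedding $V^{5/3}\subset U^2$ \cite[\S2]{HHK}, we can write $y=\sum_n\alpha_ny_n$ with $\sum|\alpha_n|\lesssim\|y\|_V$. Here each $y_n$ is a step function whose values $w_j$ satisfy $\sum\|w_j\|_2^2\le1$. For such step functions, (ii) follows from (i) and the Strichartz estimate.
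\end{proof}

The local theory is the classical energy method of \cite{NT}, which we recall.

\begin{lemma}\label{lem:loc}
Let $m\ge4$. Every datum in $X^m$ generates a unique maximal solution in $C([0,T^*);X^m)$, and $\mathcal Q$ and $\mathcal E$ are conserved. If $T^*<\infty$, then the $X^3$ norm is unbounded on $[0,T^*)$.
\end{lemma}

\begin{proof}
The operator $2iA\cdot\nabla$ is symmetric, and for $|\alpha|\le m$,
\[
\|[\partial^\alpha,A\cdot\nabla]u\|_2\lesssim\|\nabla A\|_\infty\|u\|_{H^m}+\|A\|_{H^m}\|\nabla u\|_\infty .
\]
Let $n_m(t)$ be the $X^m$ norm of the solution. The product estimates for the other terms give
\begin{equation}\label{hm}
n_m'\le C(n_3)\bigl(1+\|\nabla u\|_\infty+\|\nabla A\|_\infty\bigr)n_m .
\end{equation}
The same estimates apply to the iteration in which $A$, $\phi$ and $J$ are taken from the previous step. Since $W^{4,2}\subset W^{1,\infty}$, this iteration preserves a ball of $L^\infty X^m$ for a short time. It is a contraction in $L^\infty(L^2\oplus H^1\oplus L^2)$, because $P(\bar u\nabla w)=-P(w\nabla\bar u)$. The same difference estimate gives uniqueness. Strong continuity in time follows as usual from weak continuity and \eqref{hm}, and the conservation laws follow by differentiation.

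Finally, the logarithmic Sobolev inequality (cf.\ \cite{BG}) gives $\|\nabla f\|_\infty\lesssim(1+\|f\|_{H^3})\log(2+\|f\|_{H^4})$. So \eqref{hm} bounds $n_m$ on any finite interval on which $n_3$ is bounded.
\end{proof}

\section{Stationary Schr\"odinger equations}

In this section $A$ does not depend on time. We put $\|w\|_*^4=\sum_Q\|w\|_{L^2(Q)}^4$. It is essential that the first sum in the following estimate contains no terms with $j=k$.

\begin{lemma}\label{lem:bil}
Let $w\in W^{2,2}\cap L^\infty$ have compact support, let $1/4\le\lambda^2\lesssim1$, and let $g=(H-\lambda^2)w$. In any orthonormal coordinates put
\[
\Theta_j=\int|B||w||Dw|+\|g\|_2\|D_jw\|_2,\qquad
\Theta=\sum_j\Theta_j+\|g\|_2(\|w\|_2+\|g\|_2).
\]
Then
\[
\|w\|_*^4\lesssim\sum_{j\ne k}\Theta_j\Theta_k+\Theta^{3/2}\|g\|_2\lesssim\Theta^2 .
\]
\end{lemma}

\begin{proof}
We use the notation of \eqref{stress}. Note that $\|\mathcal F_j\|_1\lesssim\Theta_j$ and $\|q\|_1\le\Theta$.

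\Step1 Taking $X=\nabla a_r$ in \eqref{vir}, we obtain
\[
\int_{|x-x_0|<2r}(r^{-1}\tr G+r^{-3}\rho)\lesssim\Theta\qquad(r\ge1).
\]
Testing the first identity of \eqref{stress} against a cutoff then shows that
\[
\rho_r(x):=r^{-4}\int_{|y-x|<r}\rho(y)\,dy\lesssim\Theta r^{-3}.
\]
Since $\int\rho\rho_r\lesssim\|w\|_*^4$, it follows that
\[
r^2\int|q|\rho_r\lesssim\min\{\Theta^2r^{-1},\ \|g\|_2\Theta^{1/2}r^{1/2}\|w\|_*^2\}.
\]
Also $\langle\cdot\rangle^{-2}*|q|\le\|g\|_2(\langle\cdot\rangle^{-4}*\rho)^{1/2}\lesssim\|g\|_2\Theta^{1/2}$. We sum over dyadic $r\ge1$, splitting the sum at $r=\Theta^{1/2}/\|g\|_2$, and obtain
\begin{equation}\label{Err}
\mathcal R:=\int|q|\,\langle\cdot\rangle^{-2}*(\rho+|q|)\lesssim\Theta^{3/2}\|g\|_2+\Theta^{3/4}\|g\|_2^{1/2}\|w\|_*^2 .
\end{equation}

\Step2 Fix a Schwartz function $\psi\ge0$ with $\psi(0)>0$ and with $\hat\psi$ supported in $|\xi|\le1/2$. For the rest of the proof, $G,\rho,q,p,\mathcal F$ denote their convolutions with $\psi$. They are Schwartz functions, \eqref{stress} still holds, and $G\ge0$. Moreover $\|w\|_*^2\lesssim\|\rho\|_2$ and $\|\nabla\rho\|_2\le\frac12\|\rho\|_2$.

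Let $L=\log|x|$ and consider
\[
\mathcal M=\iint\partial_j\partial_kL(x-y)\bigl\{\tr G(y)\,G_{jk}(x)-G_{ij}(y)G_{ik}(x)\bigr\}\,dx\,dy .
\]
We claim that $\mathcal M\ge0$. After symmetrization in $x$ and $y$, it suffices to evaluate the integrand for $G(x)=\xi\otimes\xi$ and $G(y)=\eta\otimes\eta$. Its value is $\frac12|\xi\wedge\eta|^2$ times the trace of $\nabla^2L$ on the plane spanned by $\xi$ and $\eta$. This trace is nonnegative, because $\nabla^2L(z)=|z|^{-2}(1-2z\otimes z/|z|^2)$.

We apply \eqref{vir} with $X_k=\partial_kL*\tr G-\partial_iL*G_{ik}$. Using \eqref{stress} and $\Delta L*{}=8\pi^2(-\Delta)^{-1}$, we find
\begin{gather*}
0\le\mathcal M=8\pi^2\int p\,(-\Delta)^{-1}(\lambda^2\rho+p)-\int\mathcal F\cdot Y,\\
Y_k=\partial_kL*(\tr G-p)-\partial_iL*G_{ik}.
\end{gather*}
The first integral equals $-\frac{\lambda^2}4\|\rho\|_2^2+\frac1{16}\|\nabla\rho\|_2^2+O(\mathcal R)$. Therefore
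\begin{equation}\label{rho2}
\|w\|_*^4\lesssim\sum_k\Theta_k\|Y_k\|_\infty+\mathcal R .
\end{equation}

\Step3 In view of \eqref{Err} and \eqref{rho2}, it remains to show that $\|Y_k\|_\infty\lesssim\sum_{j\ne k}\Theta_j$. By symmetry and translation it suffices to bound $Y_4(0)$ by $\Theta'=\Theta_1+\Theta_2+\Theta_3$.

Write $z=(z',z_4)$, $r=|z'|$, $\omega=(z'/r,0)$ and $G_\perp=\sum_{j\le3}G_{jj}-G(\omega,\omega)\ge0$. Hardy's inequality in $\R^3$ gives $\int|q|/r\lesssim\Theta'$. We use \eqref{vir} with $X=\omega$. Since $\Delta r^{-1}=-4\pi\delta(z')$, we obtain
\begin{equation}\label{xray}
\int\frac{G_\perp}r+2\pi\int_\R\rho(0,z_4)\,dz_4\lesssim\Theta' .
\end{equation}
Next let $\vartheta=\arctan(z_4/r)$ and $X=\vartheta\omega$. Then
\[
G_{jk}\partial_jX_k=\frac{\sum_{j\le3}z_jG_{j4}-z_4G(\omega,\omega)}{|z|^2}+\frac\vartheta rG_\perp,\qquad
\Div X=\frac{2\vartheta}r-\frac{z_4}{|z|^2}.
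\]
Combining \eqref{vir} with the definition of $Y_4$, we get
\[
-Y_4(0)=\int\Bigl(\frac{z_4}{|z|^2}+\frac\vartheta r\Bigr)G_\perp-2\int\frac\vartheta r\,p+\int\mathcal F\cdot X .
\]
The function $\vartheta$ is harmonic in the half plane of $(r,z_4)$, so that $\Delta(\vartheta/r)=-2\pi^2\operatorname{sgn}(z_4)\delta(z')$. Hence all three terms are $O(\Theta')$, by \eqref{xray} and $X_4=0$.
\end{proof}

\begin{proposition}\label{prop:eig}
The operator $H$ has no eigenvalues.
\end{proposition}

\begin{proof}
Suppose that $Hu=\kappa u$ with $0\ne u\in H^1$. Then $\kappa>0$, and by scaling we may start with $\kappa=1$. Put $M(r)=\int_{|x|>r}|u|^2$. We record a consequence of \eqref{ell}, valid whenever $0<\kappa\le1$. If $\chi\ge0$, $|\nabla h|\lesssim1$ and $v=e^h\chi u$, then
\begin{equation}\label{locv}
\bigl\||v|(|v|+|Dv|)\bigr\|_{L^2(Q)}\lesssim\|v\|_{L^2(3Q)}^2+\|\nabla\chi\|_{L^\infty(3Q)}^2\|e^hu\|_{L^2(3Q)}^2 .
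\end{equation}

\Step1 We show that $M$ decays faster than any power. Let $r$ be large and let $w=\chi u$, where $\chi$ is a standard cutoff equal to one for $r\le|x|\le2r$ and supported in $r/2<|x|<4r$. Put $m_r=\int_{r/4<|x|<8r}|u|^2$ and $\delta_r=\|B\|_{L^2(|x|>r/2)}$. Lemma \ref{lem:bil} and \eqref{locv} give
\[
\|w\|_*^2\lesssim\Theta\lesssim\delta_r\|w\|_*^2+m_r/r .
\]
Since $\delta_r\to0$, we get $\|w\|_*^2\lesssim m_r/r$, and hence
\[
\int_{r<|x|<2r}|x||B||u||Du|\lesssim\delta_rm_r .
\]
Take a convex radial function $a$ which vanishes for $|x|\le R$, has $\nabla^2a\gtrsim1$ for $|x|\ge2R$, and satisfies $|\nabla^ja|\lesssim|x|^{2-j}$. We apply \eqref{vir} to $u$ with $X=\nabla a$. A cutoff at infinity can be removed because $u\in H^1$. We obtain
\[
\int_{|x|>2R}|Du|^2\lesssim(R^{-2}+\delta_R)M(R/4).
\]
Testing the equation against a cutoff times $u$ gives $M(4R)\lesssim\int_{|x|>2R}|Du|^2+R^{-2}M(R)$. Thus $M(4R)=o(M(R/4))$, which proves the claim.

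\Step2 Let $\delta>0$. We choose a cutoff $\chi$, a weight $h_0$, numbers $\tau\lesssim1$, $R\le\infty$ and $\epsilon>0$, and a set $U$ with $\|B\|_{L^2(U)}\le\delta$. The number $\epsilon$ and all implicit constants will be independent of $\delta$. For $|k|\le\epsilon^2\tau$ we put
\begin{gather*}
h=h_0+k\cdot x,\qquad v=v_k=e^h\chi u,\\
\mathfrak m=|B||v_0|(|v_0|+|Dv_0|)\,dx,\qquad f(k)=\int e^{2k\cdot x}d\mathfrak m,\\
S_+=H-\kappa-|\nabla h|^2,\qquad S_-=2\nabla h\cdot D+\Delta h .
\end{gather*}
Thus $f(k)\simeq\int|B||v|(|v|+|Dv|)$ and $(S_++S_-)v=e^h[H,\chi]u$. Our choice will ensure that
\begin{equation}\label{carl}
\|S_+v\|_2^2+\|S_-v\|_2^2+\frac\tau R\|v\|_2^2\lesssim\tau f(k),\qquad f(k)>0,\qquad\bar{\mathfrak m}_k(U)\ge\frac34 .
\end{equation}
In both cases below $|\nabla h|\lesssim\tau$, and the proof of \eqref{carl} starts from the commutator identity
\begin{equation}\label{comm}
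\begin{split}
2\Re\langle S_+v,S_-v\rangle={}&4\int\partial_i\partial_jh\,\bigl(\Re D_iv\overline{D_jv}+\partial_ih\,\partial_jh\,|v|^2\bigr)\\
&-\int\Delta^2h\,|v|^2+O(\tau f(k)).
\end{split}
\end{equation}

\emph{Case A: $M$ decays faster than every exponential.} For a large $\sigma$, we replace $(u,A)$ by $(u(x/\sigma),\sigma^{-1}A(x/\sigma))$, so that $\kappa=\sigma^{-2}$. We take $\chi=1$, $h_0=x_1$, $\tau=1$, $R=\infty$ and $\epsilon=1/2$. The first inequality in \eqref{carl} is immediate from \eqref{comm}. If $f(k)=0$, then $S_-v=0$. In that case $|v|$ is constant along the lines in the direction $\nabla h$, which is impossible.

To choose $U$, we work in the original variables. Let $\Sigma$ be the closed convex hull of the support of $\mathfrak m^0=|B||u|(|u|+|Du|)\,dx$. Choose a compact set $\Sigma'$ in the interior of $\Sigma$ such that $U=\Sigma\setminus\Sigma'$ satisfies $\|B\|_{L^2(U)}\le\delta$. A neighborhood of $\Sigma'$ lies in the convex hull of finitely many points of the support. Hence there is $\eta>0$ such that
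\[
\mathfrak m^0\{x;\ x\cdot e>\textstyle\max_{y\in\Sigma'}y\cdot e+\eta\}\ge\eta\qquad\text{for all unit vectors }e.
\]
The density of $\bar{\mathfrak m}_k$ with respect to $\mathfrak m^0$ is proportional to $e^{2\sigma(e_1+k)\cdot x}$, up to a factor $O(\sigma)$. Therefore $\bar{\mathfrak m}_k(\Sigma')\le1/4$ for large $\sigma$, uniformly in $k$.

\emph{Case B: $M$ does not decay faster than every exponential.} We keep $\kappa=1$. By Step 1, the function $r^{2N}M(r)$ attains its maximum at some $R=R_N$, and $R_N\to\infty$ as $N\to\infty$. We have
\begin{equation}\label{max}
M(r)\le(R/r)^{2N}M(R)\qquad(r>0).
\end{equation}
If $R_N/N\to0$, then \eqref{max} would place us in Case A. Hence $\tau=N/R$ is bounded along a sequence $N\to\infty$. We take $N$ large in this sequence, $U=\{|x|\ge R/4\}$, and
\[
h_0=N\log(|x|/R)-\epsilon N\log^2(|x|/R)
\]
with $\epsilon$ small. Let $\chi$ be a standard cutoff equal to one for $R/2\le|x|\le2R$ and supported in $R/4<|x|<4R$.

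By \eqref{max}, $\|v\|_2^2\ge\frac12e^{-4\epsilon^2N}M(R)$. Let $\mathcal Z=\{R/5<|x|<3R/5\}\cup\{5R/3<|x|<5R\}$. We divide $\mathcal Z$ into $O(N)$ annuli of width $R/N$ and use \eqref{max} on each. This gives
\begin{equation}\label{zone}
\int_{\mathcal Z}e^{2h}|u|^2\lesssim Ne^{-\epsilon N/2+10\epsilon^2N}M(R)\le\|v\|_2^2 .
\end{equation}
In particular $\|(S_++S_-)v\|_2^2\lesssim R^{-2}\|v\|_2^2$, by \eqref{ell}.

Write $r=|x|$, $\omega=x/r$ and $D_r=\omega\cdot D$. On the support of $v$,
\[
\nabla h=Nr^{-1}\omega+O(\epsilon\tau),\qquad\nabla^2h=Nr^{-2}(1-2\omega\otimes\omega)+O(\epsilon NR^{-2}).
\]
Hence the right side of \eqref{comm} is at least
\[
4N\int\frac{|Dv|^2-|\nabla h|^2|v|^2-2|D_rv|^2}{r^2}-\frac{CN}{R^2}\bigl(\epsilon\|Dv\|_2^2+(\epsilon+R^{-2})\|v\|_2^2\bigr)-C\tau f(k).
\]
Since $r^{-2}$ is harmonic,
\[
\int r^{-2}(|Dv|^2-|\nabla h|^2|v|^2)=\|v/r\|_2^2+\Re\langle S_+v,r^{-2}v\rangle .
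\]
Furthermore $\|Dv\|_2\lesssim\|v\|_2+\|S_+v\|_2$, and
\[
NR^{-2}\|D_rv\|_2^2\lesssim N^{-1}\|S_-v\|_2^2+NR^{-2}(\epsilon^2\|Dv\|_2^2+R^{-2}\|v\|_2^2).
\]
We fix $\epsilon$ small and then take $N$ large. Because $NR^{-2}=\tau/R\to0$, all errors except $C\tau f(k)$ are absorbed by $\|S_+v\|_2^2+\|S_-v\|_2^2+4N\|v/r\|_2^2$. This proves \eqref{carl}.

\Step3 Let $\mathfrak n$ be the uniform probability measure on $\{|x|\le1/\tau\}$. We apply Lemma \ref{lem:wolff} to $\mathfrak m*\mathfrak n$ and the ball $|k|\le\epsilon^2\tau/2$. We obtain points $k_j$ and disjoint convex sets $\Omega_j$ with
\begin{equation}\label{count}
\textstyle\sum_j(\tau^4|\Omega_j|)^{-1}\gtrsim1 .
\end{equation}
Fix one pair $(k,\Omega)$, and put $f=f(k)$ and $\beta=(\tau f)^{1/2}$. The normalized measure in the lemma is $\bar{\mathfrak m}_k*\bar{\mathfrak n}_k$. It gives mass $O(\tau t)$ to a slab of width $t$, so $\Omega$ has width $\gtrsim1/\tau$ in every direction.

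By John's theorem there are orthonormal coordinates $y$ centered at the barycenter of $\Omega$, with axes $e_i$, and a box $\mathsf R=\{|y_i|\le d_i\}$ with $d_1\le\dots\le d_4$, having the following properties. The box contains the $1/\tau$-neighborhood of $\Omega$, and
\begin{equation}\label{box}
|\mathsf R|\simeq|\Omega|,\qquad d_1\ge\max\{10,2/(\epsilon^2\tau)\},\qquad\int e^{2|y_i|/d_i}\,d\bar{\mathfrak m}_k\lesssim1 .
\end{equation}
Here we have enlarged the box by a constant factor and used the exponential tail in Lemma \ref{lem:wolff}. We shall prove that
\begin{equation}\label{goal}
\sum_{Q\subset2\mathsf R}\|v\|_{L^2(Q)}^4\lesssim\tau^4|\Omega|f^2 .
\end{equation}

\Step4 We apply \eqref{carl} with $k$ replaced by $k\pm e_i/d_i$. By \eqref{box}, the result is
\[
\bigl\|e^{\pm y_i/d_i}\{S_-v\pm2d_i^{-1}(D_i+\partial_ih)v+2d_i^{-2}v\}\bigr\|_2\lesssim\beta .
\]
On $10\mathsf R$ the exponential is comparable to one. Adding and subtracting, and using $\|S_-v\|_2\lesssim\beta$, we get
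\[
\|(D_i+\partial_ih)v\|_{L^2(10\mathsf R)}\lesssim d_i\beta,\qquad\|v\|_{L^2(10\mathsf R)}\lesssim d_i^2\beta .
\]
Let $\zeta$ be a cutoff adapted to $10\mathsf R$ and equal to one on $5\mathsf R$. For each $i$,
\[
\|(D_i+\partial_ih)\zeta v\|_2^2=\|D_i(\zeta v)\|_2^2+\|(\partial_ih)\zeta v\|_2^2-\int\partial_i^2h\,|\zeta v|^2 .
\]
The last term is $O(\tau R^{-1}\|v\|_2^2)=O(\beta^2)$. Hence $\|D_iv\|_{L^2(5\mathsf R)}\lesssim d_i\beta$.

Put $d_0=(R/\tau)^{1/2}$ and $d_*=\min\{d_0,d_1^2\}$. By \eqref{carl}, $\|v\|_2\lesssim d_0\beta$, and so $\|v\|_{L^2(10\mathsf R)}\lesssim d_*\beta$. Testing $S_+v$ against $\zeta^2v$ gives $\|Dv\|_{L^2(5\mathsf R)}\lesssim d_*\beta$. The lengths $l_i=\min\{d_i,d_*\}$ therefore satisfy
\begin{equation}\label{li}
\tau l_1\gtrsim1,\quad l_4\le l_1^2,\quad\|D_iv\|_{L^2(5\mathsf R)}\lesssim l_i\beta,\quad\|v\|_{L^2(5\mathsf R)}\lesssim l_1^2\beta .
\end{equation}

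We cover $2\mathsf R$ by $O(|\Omega|/(l_1l_2l_3l_4))$ boxes with half sides $l_i$. For one of them let $w=\zeta'v$, where $\zeta'$ is an adapted cutoff equal to one on the box and supported in its double. By \eqref{li}, $\|D_iw\|_2\lesssim l_i\beta$ and $\|S_+w\|_2\lesssim\beta$.

Let $\lambda^2$ be the value of $\kappa+|\nabla h|^2$ at a point of the support of $w$, so that $1/4\le\lambda^2\lesssim1$. In Case A this function is constant. In Case B it varies by $O(\tau^2d_0/R)$ on the support, and $\tau^2d_0R^{-1}\|w\|_2\lesssim\tau\beta$. Thus $g=(H-\lambda^2)w$ satisfies $\|g\|_2\lesssim\beta$. Moreover $\|w\|_2\lesssim\|Dw\|_2+\|g\|_2\lesssim l_4\beta$. In the notation of Lemma \ref{lem:bil}, we have $\Theta_j\lesssim\tau l_jf$ and $\Theta\lesssim\tau l_4f$. That lemma and \eqref{li} give
\[
\|w\|_*^4\lesssim\tau^2(l_3l_4+l_4^{3/2})f^2\lesssim\tau^2l_3l_4f^2\lesssim\tau^4l_1l_2l_3l_4f^2 .
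\]
Summing over the boxes, we obtain \eqref{goal}.

\Step5 By \eqref{locv}, \eqref{zone}, \eqref{carl} and \eqref{goal},
\[
\bigl\||v|(|v|+|Dv|)\bigr\|_{L^2(\mathsf R)}\lesssim(\tau^4|\Omega|)^{1/2}f .
\]
Indeed, the terms containing $\nabla\chi$ contribute $O(R^{-2}\|v\|_2^2)=O(f)$, and $\tau^4|\Omega|\gtrsim1$. On the other hand, $\int\bar{\mathfrak n}_k(\Omega-x)\,d\bar{\mathfrak m}_k(x)\ge1/2$ and $\bar{\mathfrak m}_k(U)\ge3/4$. Hence
\[
f\lesssim\int_U\bar{\mathfrak n}_k(\Omega-x)\,|B||v|(|v|+|Dv|)\,dx .
\]
The first factor is supported in $\mathsf R$, and its square is $O(\mathfrak n(\Omega-x))$. The Schwarz inequality now gives
\[
(\tau^4|\Omega|)^{-1}\lesssim\int_U|B|^2\,\mathfrak n(\Omega-x)\,dx .
\]
We sum over the disjoint sets $\Omega_j$ and use \eqref{count}. The result is $1\lesssim\delta^2$, which is false for small $\delta$.
\end{proof}

\begin{corollary}\label{cor:comp}
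For $\eta>0$ there is $C_\eta$, depending only on $\eta$ and a bound for $\|\nabla A\|_2$, such that for all $w\in H^1$, all $\kappa\in\R$ and all $Q$,
\[
\|w\|_{L^2(Q)}\le\eta\|w\|_{H^1}+C_\eta\|(H-\kappa)w\|_{H^{-3}} .
\]
\end{corollary}

\begin{proof}
Otherwise, after translations, there are $A_n$, $w_n$ and $\kappa_n$ such that $\|\nabla A_n\|_2$ is bounded, $\|w_n\|_{H^1}=1$, $\|w_n\|_{L^2(Q)}\ge\eta$, and $(-\Delta_{A_n}-\kappa_n)w_n\to0$ in $H^{-3}$. Along a subsequence, $A_n\to A$ and $w_n\to w\ne0$ weakly, and strongly in $L^3_{\rm loc}$. Then $\Delta_{A_n}w_n\to\Delta_Aw$ in the sense of distributions. Hence $\kappa_n$ converges and $w$ is an eigenfunction of $-\Delta_A$. This contradicts Proposition \ref{prop:eig}.
\end{proof}

\section{Dispersive estimates for the Schr\"odinger part}

In this section and the next, $(u,A)$ is a solution on $[0,T]$ given by Lemma \ref{lem:loc}, with $T\le1$, $u\ne0$ and $\mathcal Q+\mathcal E\le E_0$. For the Maxwell part we put
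\[
y_\mu=e^{-it|\nabla|}(|\nabla|A_\mu-i\partial_tA_\mu),\qquad\text{so that}\qquad y_\mu'=-ie^{-it|\nabla|}P_\mu PJ .
\]
We extend $y_\mu$ to $[T,1]$ as a constant, which extends $A$ as a free wave, and we set $K_\mu=\|y_\mu\|_V$. We assume that
\begin{equation}\label{K}
\textstyle\sum_\mu K_\mu^2\le K^2 ,
\end{equation}
and we allow constants to depend on $E_0$ and $K$.

For the Schr\"odinger part we use the spectral decomposition of $H=H(t)$. Let $\mathcal C_\nu$ be the set of functions $f(x)=f_0(x/\nu^2)$, where $f_0$ is smooth, $\|f_0\|_{C^4}\le1$, and $f_0$ is supported in $[1/4,4]$ (in $[-1,4]$ if $\nu=1$). Take a standard dyadic partition of unity $\sum_\nu\varphi_\nu=1$ on $[0,\infty)$ with these supports, and put
\[
u_\nu=\varphi_\nu(H)u,\qquad e_\nu=\nu\sup_{[0,T]}\|u_\nu\|_2,\qquad\te_\nu=\sum_{\nu'}\frac{\nu\nu'}{\nu^2+\nu'^2}\,e_{\nu'} .
\]
Functions of the form $f(H)u$ are taken to be zero for $t>T$ in all norms.

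Let $D_t=\partial_t+i\phi$ and $E=-\partial_tA-\nabla\phi$. Then $iD_tu=Hu$, and
\begin{equation}\label{V}
V:=[D_t,H]=-2iE\cdot D-i|u|^2
\end{equation}
is symmetric. By the conservation laws and the Sobolev inequality,
\[
\|E\|_2+\|u\|_4+\|\phi\|_4+\|\nabla\phi\|_4\lesssim1 .
\]
With $R(z)=(H-z)^{-1}$, the Helffer--Sj\"ostrand formula \cite[Ch.\,8]{DS} gives
\begin{equation}\label{HS}
[D_t,f(H)]=-\frac1\pi\int_{\mathbb C}\bar\partial\tilde f(z)\,R(z)VR(z)\,dm(z).
\end{equation}
For $f\in\mathcal C_\nu$, the extension $\tilde f$ is supported where $\Re z\in\operatorname{supp}f$ and $|\Im z|\le\nu^2$. It satisfies $|\bar\partial\tilde f|\lesssim\nu^{-2}(|\Im z|/\nu^2)^n$ with $n=2$. For $f=\varphi_\nu^2$ any $n$ is available.

\begin{lemma}\label{lem:source}
If $f\in\mathcal C_\nu$, then $v=f(H)u$ satisfies $i\partial_tv=Hv+F$ with
\[
\nu\|v\|_2+\|F\|_2\lesssim\te_\nu .
\]
\end{lemma}

\begin{proof}
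The bound for $v$ is clear. We have $F=\phi v+i[D_t,f(H)]u$ and $\|\phi v\|_2\lesssim\|v\|_4\lesssim\te_\nu$. On the support of $\tilde f$, the operator $R(z)$ maps $L^{4/3}$ to $L^2$ with norm $O(\nu/|\Im z|)$. By \eqref{V} and \eqref{bern},
\[
\|VR(z)u_{\nu'}\|_{4/3}\lesssim\nu'^2\|R(z)u_{\nu'}\|_2\lesssim\frac{\nu^2}{|\Im z|}\,\frac{\nu'e_{\nu'}}{\nu^2+\nu'^2}.
\]
We insert these bounds in \eqref{HS} and sum over $\nu'$.
\end{proof}

Next we measure the concentration of the field on an interval $I\in\mathcal I_\nu$. Put $A^l=\sum_{\mu\le\nu}A_\mu$, $A^h=A-A^l$, and
\[
b_I=\nu^{-1/2}\|(A^l)^I\|_8+\bigl(\nu^{-2/5}\|(\nabla A^l)^I\|_{5/2}+\nu^{3/5}\|(A^h)^I\|_{5/2}\bigr)^{10/3}.
\]

\begin{lemma}\label{lem:b}
We have $\sum_{I\in\mathcal I_\nu}b_I^2\lesssim1$ uniformly in $\nu$.
\end{lemma}

\begin{proof}
Lemma \ref{lem:wave}(ii), \eqref{K} and the Littlewood--Paley inequality give $\|A^l\|_{L^2L^8}+\nu^{-1}\|\partial_tA^l\|_{L^2L^8}\lesssim1$. With \eqref{sup}, this handles the first term of $b_I$.

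For the other terms we use $\|\nabla A_\mu\|_{Z_\mu}\lesssim K_\mu$ and take norms in $\ell^{20/3}(\mathcal I_\nu)$. If $\mu\le\nu$, passing from $\mathcal I_\mu$ to $\mathcal I_\nu$ costs a factor $(\nu/\mu)^{3/20}$. So $A_\mu$ contributes $(\mu/\nu)^{1/4}K_\mu$. If $\mu>\nu$, the passage costs $(\mu/\nu)^{2/5-3/20}$ by H\"older's inequality. So $A_\mu$ contributes $(\nu/\mu)^{7/20}K_\mu$. Both series converge.
\end{proof}

Let $Q_\nu$ run over the lattice cubes of side $1/\nu$. For an interval $I$ we define
\[
\|v\|_{\nu,I}=\Bigl(\sum_{Q_\nu}\bigl\|\,\|v\|_{L^\infty(Q_\nu)}+\|Dv\|_{L^4(Q_\nu)}\bigr\|_{L^2(I)}^{10/3}\Bigr)^{3/10}.
\]
The following is our main linear estimate.

\begin{proposition}\label{prop:disp}
There is a sequence $\epsilon_\nu\to0$, depending only on $E_0$ and $K$, such that for all $f\in\mathcal C_\nu$,
\[
\Bigl(\sum_{I\in\mathcal I_\nu}\|f(H)u\|_{\nu,I}^{40/17}\Bigr)^{17/40}\le\epsilon_\nu\,\nu^{1/2}\,\te_\nu .
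\]
\end{proposition}

\begin{proof}
\emph{Step} 1. Fix $I\in\mathcal I_\nu$ and write $b=b_I$. We replace $v=f(H)u$ and $A$ by
\[
(\nu\te_\nu)^{-1}v(t/\nu^2,x/\nu)\qquad\text{and}\qquad\nu^{-1}A(t/\nu^2,x/\nu),
\]
keeping the same letters. Now $|I|=\nu$, and by Lemma \ref{lem:source},
\begin{equation}\label{resc}
\begin{gathered}
i\partial_tv=Hv+F,\qquad\|v\|_{H^1}+\|Dv\|_2+\|\nabla A\|_2+\|A^l\|_\infty\lesssim1,\\
\|F\|_2+\|\partial_tA\|_2\lesssim\nu^{-1},\\
\|(A^l)^I\|_8\le b,\qquad\|(\nabla A^l)^I\|_{5/2}+\|(A^h)^I\|_{5/2}\le b^{3/10}.
\end{gathered}
\end{equation}
For a subinterval $I'$ of $I$ on which the solution is defined, put
\[
\|v\|_{\mathcal Y}=\Bigl(\sum_Q\|v\|_{L^2(I'\times Q)}^{10/3}\Bigr)^{3/10},\qquad N(I')=\sup_{f\in\mathcal C_\nu}\|v\|_{\mathcal Y}.
\]
Then $N(I')^2\lesssim|I'|$, and $N(I')^2$ is subadditive in $I'$. Up to a constant factor, $Hv$ is again of the same form as $v$. If $\nu\ge2$, so is $\tilde v=H^{-1}v$. Thus \eqref{ell} gives
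\begin{equation}\label{locN}
\Bigl(\sum_Q\|[v]_Q\|_{L^2(I')}^{10/3}\Bigr)^{3/10}\lesssim N(I').
\end{equation}
Put $d_I=N(I)^2/\nu\lesssim1$. In the original variables, \eqref{locN} says that $\|f(H)u\|_{\nu,I}\lesssim\te_\nu(\nu d_I)^{1/2}$. We shall prove that
\begin{equation}\label{dI}
\max_Id_I\to0\quad(\nu\to\infty),\qquad d_I^{65/56}\lesssim\nu^{-1}+b_I^2 .
\end{equation}
Since $20/17>65/56$, \eqref{dI} and Lemma \ref{lem:b} imply $\sum_Id_I^{20/17}\to0$, which is the assertion.

\Step2 We prove the first part of \eqref{dI}. Let $|I'|\le\ell=\nu^{2/3}$, and let $H_0$ be the value of $H$ at a point of $I'$. By \eqref{resc},
\[
\|(H-H_0)v\|_{H^{-3}}\lesssim\|(H-H_0)v\|_1\lesssim\ell/\nu\qquad\text{on }I'.
\]
Let $\zeta(t)$ be supported in $I'$, with bounded derivative, and equal to one except within distance one of the endpoints. Then $\|(i\partial_t-H_0)\zeta v\|_{L^2H^{-3}}\lesssim1$. We take the Fourier transform in $t$ and apply Corollary \ref{cor:comp} at each frequency. For every $\eta>0$ we obtain
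\[
\sup_Q\|v\|_{L^2(I'\times Q)}^2\lesssim\eta^2\ell+C_\eta^2+1 .
\]
Together with $\sum_Q\|v\|^2_{L^2(I'\times Q)}\lesssim\ell$, this gives $N(I')^2=o(\ell)$ as $\nu\to\infty$, uniformly. Subadditivity yields the claim.

\Step3 For the second part of \eqref{dI} we put $\ell=\min\{\nu,b^{-2}\}$. We may assume that $\ell$ is large. By subadditivity it suffices to prove
\begin{equation}\label{Nl}
N^2:=N(I')^2\lesssim\ell^{9/65}\qquad\text{when }|I'|\le\ell .
\end{equation}
Let $r=\ell^{10/13}$, and let $\mathsf Q$ run over the lattice cubes of side $r$. For fixed $v$ put
\[
\Phi_{\mathsf Q}=r^{-1}\int_{I'}\int_{3\mathsf Q}(|v|^2+|Dv|^2),\qquad\alpha_{\mathsf Q}=\|(A^l)^I\|_{L^8(3\mathsf Q)} .
\]
Then $\sum\Phi_{\mathsf Q}\lesssim\ell/r=\ell^{3/13}$ and $\sum\alpha_{\mathsf Q}^8\lesssim b^8$. We first show that
\begin{equation}\label{Phi}
\Phi_{\mathsf Q}\lesssim\Phi:=1+\ell^{-3/20}N^2 .
\end{equation}

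Let $\jmath=\Im\bar vDv$, and let $a=a_r$ be centered in $\mathsf Q$. The Morawetz identity reads
\begin{align*}
\frac d{dt}\int\nabla a\cdot\jmath={}&2\int\partial_i\partial_ka\,\Re D_iv\overline{D_kv}-\frac12\int\Delta^2a\,|v|^2+2\int\partial_ka\,B_{ki}\jmath_i\\
&-\int\nabla a\cdot\partial_tA\,|v|^2+O\bigl(\|F\|_2(\|v\|_2+\|Dv\|_2)\bigr).
\end{align*}
The last two terms are $O(1/\nu)$ by \eqref{resc}, and $\int\nabla a\cdot\jmath=O(1)$. In the magnetic term we integrate by parts in the contribution of $A^h$. That term is then bounded by
\[
C\int(|\nabla A^l|+|A^h|)(|\jmath|+|\nabla\jmath|).
\]
Since $\|\jmath\|_{H^1(Q)}\lesssim[v]_Q^2$, its integral over $I'$ is $O(b^{3/10}N^2)$, by \eqref{resc}, \eqref{locN} and H\"older's inequality in $Q$. Consequently $r^{-1}\int_{I'}\int_{5\mathsf Q}|Dv|^2\lesssim\Phi$, and the same holds for $\tilde v$. Testing $v=H\tilde v$ against a squared cutoff times $v$ bounds the remaining part of $\Phi_{\mathsf Q}$. This proves \eqref{Phi}.

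\Step4 Let $w=\chi v$, where $\chi$ is a standard cutoff equal to one on $\mathsf Q$ and supported in $3\mathsf Q$. Let $N_{\mathsf Q}$ be the left side of \eqref{locN} for $v$ plus that for $\tilde v$, with the sums restricted to the cubes $Q$ meeting $3\mathsf Q$. Then $\sum N_{\mathsf Q}^{10/3}\lesssim N^{10/3}$.

For a large constant $n$, we write $1=\Pi_-+\Pi+\Pi_+$, where $\Pi_-$ and $\Pi_+$ are smooth cutoffs to $|\xi|\lesssim1/n$ and $|\xi|\gtrsim n$. Convolution with an integrable kernel is bounded on $\mathcal Y$. Hence $\|\Pi_+w\|_{\mathcal Y}\lesssim n^{-1}\|\nabla w\|_{\mathcal Y}\lesssim n^{-1}N_{\mathsf Q}$. For $\Pi_-$ we use
\[
w=-\Div(\chi D\tilde v)+(\nabla\chi+i\chi A)\cdot D\tilde v .
\]
We estimate $A\cdot D\tilde v$ in $L^1(Q)$, using $\|A\|_{L^2(Q)}\lesssim b^{3/10}$. This gives, with a constant independent of $n$,
\begin{equation}\label{lowhigh}
\|\Pi_+w\|_{\mathcal Y}+\|\Pi_-w\|_{\mathcal Y}\lesssim(n^{-1}+r^{-1}+b^{3/10})N_{\mathsf Q}.
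\end{equation}

For $\Pi w$ we use the equation
\[
(i\partial_t+\Delta)w=\chi(F+2iA\cdot Dv-|A|^2v)+2\nabla\chi\cdot(Dv+iAv)+(\Delta\chi)v .
\]
We apply Lemma \ref{lem:ST} with $g_1=\chi F$ and $g_2=2\nabla\chi\cdot Dv+(\Delta\chi)v$. The terms containing only $A^l$ form $g_3$, and the rest form $g_4$. Then
\[
\|g_3\|_{L^{8/5}_xL^2_t}\lesssim\alpha_{\mathsf Q}(r\Phi_{\mathsf Q})^{1/2},\qquad\|g_4\|_{L^1(Q)}\lesssim\|A^h\|_{L^{5/2}(Q)}[v]_Q .
\]
If $t_0$ is the left endpoint of $I'$, we obtain
\begin{equation}\label{mid}
\|\Pi w\|_{\mathcal Y}\le C_n\Bigl\{\|\chi v(t_0)\|_2+\int_{I'}\|\chi F\|_2\,dt+\Phi_{\mathsf Q}^{1/2}(1+r^{11/16}\alpha_{\mathsf Q})+b^{3/10}N_{\mathsf Q}\Bigr\}.
\end{equation}

We take the $\ell^{10/3}$ norm in $\mathsf Q$. The first two terms are $O(1)$, even in $\ell^2$. For the third, \eqref{Phi} gives $\sum\Phi_{\mathsf Q}^{5/3}\lesssim\Phi^{5/3}\ell^{3/13}$. Since $r^{11/16}b\le\ell^{3/104}$, H\"older's inequality also gives
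\[
\sum\Phi_{\mathsf Q}^{5/3}(r^{11/16}\alpha_{\mathsf Q})^{10/3}\lesssim\ell^{5/52}\Bigl(\sum\Phi_{\mathsf Q}^{20/7}\Bigr)^{7/12}\lesssim\Phi^{5/3}\ell^{5/52+7/52}=\Phi^{5/3}\ell^{3/13}.
\]
We take the supremum over $f$, fix $n$ large, and then take $\ell$ large. The terms with $N_{\mathsf Q}$ in \eqref{lowhigh} and \eqref{mid} are absorbed, and we arrive at
\[
N^2\lesssim\ell^{9/65}\Phi=\ell^{9/65}(1+\ell^{-3/20}N^2).
\]
Since $9/65<3/20$, this proves \eqref{Nl}.
\end{proof}

\section{A priori estimates at the energy level}

For three frequencies $\mu,\nu_1,\nu_2$ we put
\[
\Lambda=\max\{\mu,\nu_1,\nu_2\},\qquad\theta=\mu\nu_1\nu_2/\Lambda^3,\qquad\Gamma=\min\{\epsilon_{\nu_1}\epsilon_{\nu_2}\theta^{1/6},\ T\Lambda\theta\}.
\]
Note that $\theta$ does not exceed the ratio of any two of the frequencies. Thus, if one frequency is fixed, the sum of $\theta^c$ over the other two is bounded for every $c>0$. Moreover
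\begin{equation}\label{Gamma}
\Gamma\le\varepsilon(T)\theta^{1/7},\qquad\varepsilon(T)\to0\quad(T\to0),
\end{equation}
where $\varepsilon(T)$ depends only on $T$, $E_0$ and $K$. Indeed, if $\theta$ is small we use $\theta^{1/6}\ll\theta^{1/7}$. If not, the three frequencies are comparable. Then $\epsilon_{\nu_1}$ is small when $\Lambda$ is large, and $T\Lambda$ is small when $\Lambda$ is bounded.

\begin{lemma}\label{lem:tri}
Let $v_i=f_i(H)u$ with $f_i\in\mathcal C_{\nu_i}$. Let $W$ be a divergence free vector field with Fourier support in that of $P_\mu$. Then
\[
\Bigl|\int_0^T\!\!\int W\cdot Dv_1\,\bar v_2\Bigr|\lesssim\Gamma\,\|W\|_{Z_\mu}\te_{\nu_1}\te_{\nu_2}.
\]
\end{lemma}

\begin{proof}
Since $\Div W=0$, we can move $D$ to the other factor. So we may assume $\nu_1\le\nu_2$. We normalize $\|W\|_{Z_\mu}=1$ and omit the factors $\te_{\nu_i}$.

The quantity $\|v\|_{\nu,I}^{10/3}$ is superadditive in $I$, and $17/40-3/10=1/8$. Hence Proposition \ref{prop:disp}, H\"older's inequality and the definition of $Z_\mu$ give
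\begin{equation}\label{fine}
\bigl\|\|v_i\|_{\nu_i,I}\bigr\|_{\ell^{40/17}(\mathcal I_\Lambda)}\lesssim\epsilon_{\nu_i}\Lambda^{1/8}\nu_i^{3/8},\qquad
\bigl\|\|W^I\|_{5/2}\bigr\|_{\ell^{20/3}(\mathcal I_\Lambda)}\le\Lambda^{3/20}\mu^{1/4}.
\end{equation}
We have $3/20+2\cdot17/40=1$, and on each $I$,
\[
\|v\|_{L^{10/3}_xL^2_t}\le\nu^{-6/5}\|v\|_{\nu,I},\qquad\|Dv\|_{L^{10/3}_xL^2_t}\le\nu^{-1/5}\|v\|_{\nu,I}.
\]

Suppose first that $\mu\le\nu_2=\Lambda$. The integral over $I$ is at most
\[
\nu_1^{-1/5}\nu_2^{-6/5}\|W^I\|_{5/2}\|v_1\|_{\nu_1,I}\|v_2\|_{\nu_2,I}.
\]
By \eqref{fine}, the sum over $I$ is $\lesssim\epsilon_{\nu_1}\epsilon_{\nu_2}(\mu/\Lambda)^{1/4}(\nu_1/\Lambda)^{7/40}$. Alternatively, at each time \eqref{bern} gives
\[
\|W\|_4\|Dv_1\|_4\|v_2\|_2\lesssim\mu\nu_1/\nu_2=\Lambda\theta .
\]

Now suppose that $\nu_2<\mu=\Lambda$. We write $W_k=\mu^{-1}\partial_j\Xi_{jk}$ with $\Xi_{jk}=\mu\Delta^{-1}(\partial_jW_k-\partial_kW_j)$. The tensor $\Xi$ is obtained from $W$ by convolution with a kernel bounded in $L^1$, so it obeys the same estimates. As $\Xi$ is antisymmetric, integration by parts bounds the integral by
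\[
C\mu^{-1}\iint|\Xi|\bigl(|Dv_1||Dv_2|+|B||v_1||v_2|\bigr).
\]
By \eqref{bern} this is $\lesssim T\nu_1\nu_2/\mu=T\Lambda\theta$. For the other bound, the first product is estimated as before. For the second product we have
\begin{align*}
\int_I\int|\Xi||B||v_1||v_2|&\le\sum_{Q_{\nu_2}}\|\Xi^I\|_{L^2(Q_{\nu_2})}\|Bv_1\|_{L^2(I\times Q_{\nu_2})}\|v_2\|_{L^2(I;L^\infty(Q_{\nu_2}))}\\
&\lesssim\nu_2^{-2/5}\|\Xi^I\|_{5/2}\|v_1\|_{\nu_1,I}\|v_2\|_{\nu_2,I}.
\end{align*}
Here we have grouped the cubes $Q_{\nu_2}$ into cubes $Q_{\nu_1}$ in the middle factor, and used $\|B\|_2\lesssim1$. Thus both products contribute at most
\[
C\mu^{-1}(\nu_1\nu_2)^{-1/5}\|\Xi^I\|_{5/2}\|v_1\|_{\nu_1,I}\|v_2\|_{\nu_2,I}.
\]
By \eqref{fine}, the sum over $I$ is $\lesssim\epsilon_{\nu_1}\epsilon_{\nu_2}\theta^{7/40}$. Since $7/40>1/6$, the lemma follows.
\end{proof}

\begin{lemma}\label{lem:sys}
Under the assumption \eqref{K}, we have
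\begin{align}
K_\mu&\le\|y_\mu(0)\|_2+C\sum_{\nu_1,\nu_2}\Gamma\,\te_{\nu_1}\te_{\nu_2},\label{sysK}\\
e_\nu^2&\le\nu^2\|u_\nu(0)\|_2^2+C\te_\nu\sum_{\nu/4\le\nu_1\le4\nu}\ \sum_{\mu,\nu_2}\Gamma\,K_\mu\te_{\nu_2}+CT\te_\nu^2 .\label{syse}
\end{align}
\end{lemma}

\begin{proof}
By duality, the $5/3$-variation of $y_\mu$ is at most the supremum of $|\iint J\cdot\overline W|$ over
\[
W=\sum_j1_{I_j}e^{it|\nabla|}PP_\mu w_j,\qquad\sum_j\|w_j\|_2^{5/2}\le1 .
\]
We expand $u=\sum u_\nu$ in $J$ and apply Lemmas \ref{lem:wave}(i) and \ref{lem:tri}. This gives \eqref{sysK}.

Next, by \eqref{HS} with $f=\varphi_\nu^2$,
\[
\frac d{dt}\|u_\nu\|_2^2=-\frac1\pi\sum_{\nu_1,\nu_2}\int\bar\partial\tilde f(z)\,\langle VR(z)u_{\nu_1},R(\bar z)u_{\nu_2}\rangle\,dm(z).
\]
If neither $\nu_1$ nor $\nu_2$ lies in $[\nu/4,4\nu]$, the inner product is holomorphic on the support of $\tilde f$, and the integral vanishes. By symmetry we may therefore assume $\nu/4\le\nu_1\le4\nu$. We have
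\[
R(z)u_{\nu_i}=C(\nu^2/|\Im z|)^5\nu^{-2}f_i(H)u\qquad\text{with }f_i\in\mathcal C_{\nu_i},
\]
and $\int|\bar\partial\tilde f|(\nu^2/|\Im z|)^{10}dm\lesssim\nu^2$.

We split $V=2i\partial_tA\cdot D+V_\phi$. For the first part, we integrate over $[0,t]$ and apply Lemma \ref{lem:tri} to $W=1_{[0,t]}\partial_tA_\mu$. By Lemma \ref{lem:wave}(ii), $\|W\|_{Z_\mu}\lesssim K_\mu$. This gives the second term in \eqref{syse}.

The operator $V_\phi=2i\nabla\phi\cdot D-i|u|^2$ is symmetric. We let it act on the factor of lower frequency and use $\|V_\phi w\|_2\lesssim\|Dw\|_4+\|w\|_\infty$ together with \eqref{bern}. For $v_i=f_i(H)u$ we get
\[
|\langle V_\phi v_1,v_2\rangle|\lesssim\min\{\nu_1/\nu_2,\nu_2/\nu_1\}\,e_{\nu_1}e_{\nu_2},
\]
since here $f_i$ is a bounded multiple of $\varphi_{\nu_i}$. Summation gives the last term in \eqref{syse}.
\end{proof}

We now introduce the frequency envelope of the data:
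\[
a_\nu=\nu\|u_\nu(0)\|_2+\|y_\nu(0)\|_2,\qquad c_\nu=\sum_{\nu'}\min\{\nu/\nu',\nu'/\nu\}^{1/10}a_{\nu'} .
\]
By the spectral theorem, $\sum c_\nu^2\le C(E_0)$.

\begin{proposition}\label{prop:env}
There is $T_0=T_0(E_0)>0$ such that, if $T\le T_0$, then $e_\nu+K_\nu\le2c_\nu$ for all $\nu$. Here \eqref{K} is not assumed.
\end{proposition}

\begin{proof}
Consider $\sup_\nu(e_\nu+K_\nu)/c_\nu$ as a function of the length of the time interval. It is at most one for the length zero. It is continuous, because each quotient is continuous and the quotients tend to zero uniformly as $\nu\to\infty$. Indeed, the regularity of the solution gives $e_\nu+K_\nu=O(\nu^{-1})$, whereas $\nu^{1/10}c_\nu$ is bounded from below.

It therefore suffices to improve the bound $e_\nu+K_\nu\le3c_\nu$. This bound implies \eqref{K} with $K=K(E_0)$, and also $\te_\nu\lesssim c_\nu\lesssim1$. For any two of the three frequencies in $\theta$, the ratio of the corresponding values of $c$ is at most $\theta^{-1/10}$. Since $1/7>1/10$, Lemma \ref{lem:sys} and \eqref{Gamma} give
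\[
e_\nu+K_\nu\le a_\nu+C\bigl(\varepsilon(T)+(\varepsilon(T)+T)^{1/2}\bigr)c_\nu .
\]
This is at most $2c_\nu$ if $T_0$ is small.
\end{proof}

\section{Global existence of solutions}

\begin{proof}[Proof of Theorem \ref{thm1}]
The system is invariant under $(u,A)(t)\mapsto(\bar u,-A)(-t)$, so we consider only $t\ge0$. The case $u=0$ is trivial. Suppose that $T^*<\infty$. By a time translation we may assume that $T^*\le T_0$, and that $T^*$ is as small as we wish in terms of $E_0$. Below we work on $[0,T]$ with $T<T^*$. The constants may depend on the $X^m$ norm of the data at $t=0$, but not on $T$. By Lemma \ref{lem:loc}, it suffices to bound the $X^3$ norm.

\Step1 We prove that
\begin{equation}\label{s}
e_\nu+K_\nu\lesssim\nu^{-s}
\end{equation}
for $s=9/10$. Since $a_\nu\lesssim\nu^{-1}$, Proposition \ref{prop:env} gives \eqref{s} for $s=1/10$, and also \eqref{K} with $K=K(E_0)$.

Assume \eqref{s} for some $s\in[1/10,9/10]$. Then $\te_\nu\lesssim\nu^{-s}$. Put $\eta=(1-s)/10$, $s'=s+\eta$ and $\alpha=s-\eta>0$. We have $\Gamma\lesssim\theta^{(1-\alpha)/6}(\Lambda\theta)^\alpha$. The product of any two of the three frequencies is at least $\theta\Lambda^2$. Hence each summand in \eqref{sysK} and \eqref{syse} is bounded by
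\[
C\Gamma(\theta\Lambda^2)^{-s}\lesssim\theta^{(1-\alpha)/6-\eta}\Lambda^{-s'},
\]
and the exponent of $\theta$ is positive. It follows that
\[
K_\mu\lesssim\mu^{-s'},\qquad e_\nu^2\le C\nu^{-2}+C\nu^{-s'}\te_\nu+C(E_0)T\te_\nu^2 .
\]
The number $\mathcal S=\sup\nu^{s'}e_\nu$ is finite by the regularity of the solution. Since $s'\le0.91$, we have $\te_\nu\le C\mathcal S\nu^{-s'}$ with an absolute constant. As $T$ is small, we conclude that $\mathcal S\lesssim1$. So \eqref{s} holds for $s'$, and finitely many steps lead to $s=9/10$.

\Step2 We bound the $X^2$ norm. By \eqref{s}, \eqref{bern} and Lemma \ref{lem:wave}(ii), the norms
\[
\|u\|_{12},\quad\|Du\|_3,\quad\|\nabla A\|_3,\quad\|A\|_6,\quad\|\nabla\phi\|_6
\]
are bounded uniformly in time, and $\|\partial_tA\|_{L^2L^6}$ is bounded. The function $w=Hu$ satisfies $iD_tw=Hw+iVu$. Hence
\[
\frac d{dt}\|w\|_2\le\|Vu\|_2\lesssim\|E\|_6\|Du\|_3+\|u\|_6^3,
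\]
and $\|Hu\|_2$ is bounded. From $\Delta u=-Hu+2iA\cdot Du-|A|^2u$ we see that $\|u\|_{H^2}$ is bounded, and therefore so is $\|Du\|_4$. Since $|\rot J|\lesssim|Du|^2+|B||u|^2$, we get
\[
\|PJ\|_{H^1}\lesssim\|J\|_2+\|\rot J\|_2\lesssim1 .
\]
The energy inequality for the wave equation now bounds $(A,\partial_tA)$ in $H^2\oplus H^1$.

\Step3 Put $\mathcal S_3=1+\|Dw\|_2+\|A\|_{H^3}+\|\partial_tA\|_{H^2}$. By Step 2, $u$ and $A$ are bounded in $L^p$ for $2\le p<\infty$, and $\nabla u$, $\nabla A$ and $E$ are bounded in $L^4$. We differentiate the expression for $\Delta u$ and use
\[
\|A\nabla^2u\|_2\le\|A\|_6\|\nabla^2u\|_3\lesssim\|u\|_{H^3}^{2/3}.
\]
This gives $\|u\|_{H^3}\lesssim\mathcal S_3$. By the Sobolev inequality,
\[
\|w\|_4+\|DDu\|_4+\|\nabla E\|_4+\|\nabla B\|_4+\|B\|_8\lesssim\mathcal S_3 .
\]
We have
\[
\frac d{dt}\|Dw\|_2^2=\langle Vw,w\rangle+2\Re\langle DVu,Dw\rangle,
\]
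and the terms satisfy
\begin{align*}
|\langle Vw,w\rangle|&\le2\|E\|_4\|w\|_4\|Dw\|_2\lesssim\mathcal S_3^2,\\
\|DVu\|_2&\lesssim\|\nabla E\|_4\|Du\|_4+\|E\|_4\|DDu\|_4+\|u\|_8^2\|Du\|_4\lesssim\mathcal S_3 .
\end{align*}
For the wave equation we use
\[
\|\nabla\rot J\|_2\lesssim\|Du\|_4\|DDu\|_4+\|\nabla B\|_4\|u\|_8^2+\|B\|_8\|u\|_8\|Du\|_4\lesssim\mathcal S_3 .
\]
Gronwall's inequality now bounds $\mathcal S_3$, and hence the $X^3$ norm, on $[0,T^*)$. This contradicts Lemma \ref{lem:loc}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
By the spectral theorem, $\mathcal N_s(0)^2\simeq\sum\nu^{2s}a_\nu^2$. Since $s<1/10$, we have $\sum\nu^{2s}c_\nu^2\lesssim\sum\nu^{2s}a_\nu^2$. Thus Proposition \ref{prop:env} gives $\mathcal N_s(t)\le C\mathcal N_s(0)$ for $|t|\le T_0$. The time $T_0$ depends only on the conserved quantities, so this estimate can be iterated.
\end{proof}

\end{document}
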